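\documentclass[a4paper,11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\Tor}{\mathrm{T}}
\newcommand{\Cl}{\mathbb{C}\mathrm{l}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\cb}{\bar{c}}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Extremal metrics for scalar curvature]{Existence and non-existence of extremal metrics for scalar curvature}
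\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Riemannian metric is length-extremal if it cannot be enlarged in a way that increases its scalar curvature.
Gromov asked which closed manifolds carry such a metric, and whether all manifolds admitting non-negative scalar curvature do.
We prove that every closed simply connected manifold of dimension at least five carries a length-extremal metric, and even a length-rigid one.
In general the answer to the second question is negative: the product of $\Sph^2$ with a surface of genus at least two has no length-extremal metric.
For the existence theorem, we use the Clifford-linear family index of Lockman--Zeidler to show that long warped bands over products of spheres are rigid without any boundary condition.
A maximum principle spreads the rigidity from such a band to the whole manifold, and a dual maximum principle leads to the obstruction.
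\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Llarull~\cite{Llarull}, the round metric on the sphere cannot be enlarged without lowering its scalar curvature somewhere.
Following Gromov, a metric $g_0$ on a manifold $M$ is called \emph{length-extremal} if every metric $g$ on $M$ with
\begin{equation}\label{eq:compare}
 g\geq g_0 \qquad\text{and}\qquad \scal_g\geq\scal_{g_0}
\end{equation}
satisfies $\scal_g=\scal_{g_0}$.
It is \emph{length-rigid} if \eqref{eq:compare} forces $g=g_0$.
Assuming $g\geq g_0$ only on $2$-vectors gives the stronger notions of area-extremality and area-rigidity.
All metrics in this article are smooth.

Gromov~\cite{Gromov96}, \cite[Problem~C]{Gromov18} posed the problem of deciding which manifolds admit extremal or rigid metrics.
In particular, he asked whether every closed manifold which has a metric of non-negative scalar curvature also has a length-extremal one.

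Goette--Semmelmann proved extremality for metrics with non-negative curvature operator and non-zero Euler characteristic~\cite{GS}, and for K\"ahler metrics of positive Ricci curvature~\cite{GSKahler}.
Bettiol--Goodman~\cite{BG} treated a class of four-manifolds with non-negative sectional curvature.
When the Euler characteristic vanishes, another source of harmonic spinors is needed.
Extending the spectral flow argument of Li--Su--Wang~\cite{LSW}, Lockman--Zeidler~\cite{LZ} obtained one on products of convex hypersurfaces from a torus of twisted Clifford-linear Dirac operators whose family index is the Bott class; see also Frenck--Schick--Sch\"onlinner~\cite{FSS}.
In each of these results a sharp curvature estimate has to hold on the entire manifold, and this leaves few possibilities for the topology.

Our approach is to use the family of Lockman--Zeidler only on a neighborhood of a hypersurface, and to reach the rest of the manifold by unique continuation.
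This gives the first main result.

\begin{theoremx}\label{thm:existence}
Let $M=W_-\cup W_+$ be a closed $n$-manifold obtained by gluing two compact manifolds along their common boundary.
Suppose that
\begin{itemize}
\item $\partial W_\pm$ is diffeomorphic to $N/\Gamma$, where $N$ is a product of round spheres of dimensions $\geq2$ and $\Gamma$ is a finite group acting freely by isometries,
\item $W_-$ and $W_+$ have handle decompositions with all indices $\leq n-2$.
\end{itemize}
Then $M$ admits a length-rigid metric.
\end{theoremx}

Taking $W_-$ to be a disk solves Gromov's problem for lengths in the high-dimensional simply connected case.

\begin{corollaryx}\label{cor:simply-connected}
Every closed simply connected manifold $X$ of dimension $\geq5$ admits a length-rigid metric.
So does $X\times N/\Gamma$ for every $N/\Gamma$ as above.
\end{corollaryx}

There is no spin assumption here.
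The corollary applies, for instance, to all exotic spheres of dimension $\geq5$, including those without metrics of positive scalar curvature~\cite{Hitchin}.
The second main result shows that some hypothesis on the fundamental group is necessary.

\begin{theoremx}\label{thm:obstruction}
Let $M$ be a closed connected oriented manifold of dimension $3\leq n\leq7$ on which the cup product $H^1(M;\Z)\times H^1(M;\Z)\to H^2(M;\Z)$ is non-zero.
If $M$ admits a length-extremal metric, then $M$ fibers over the circle.
\end{theoremx}

Let $F$ be a closed oriented surface of genus $\geq2$ and let $n\geq4$.
Then $F\times\Sph^{n-2}$ has a product metric of positive scalar curvature.
It does not fiber over the circle, since no non-trivial homomorphism $\pi_1(F)\to\Z$ has a finitely generated kernel.
Hence Gromov's question has a negative answer, whether or not the extremal metric is required to have non-negative scalar curvature.

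\begin{corollaryx}
For $4\leq n\leq7$, the manifold $F\times\Sph^{n-2}$ admits a metric of positive scalar curvature, but no length-extremal and no area-extremal metric.
\end{corollaryx}

By contrast, the standard product metric on $\Tor^2\times\Sph^{n-2}$ is area-extremal~\cite[Theorem~A]{LZ}, so the fibered case in Theorem~\ref{thm:obstruction} occurs.

The closest predecessors of our spinorial argument are the rigidity theorems for log-concave warped products of Cecchini--Zeidler~\cite{CZ} and B\"ar--Brendle--Hanke--Wang~\cite{BBHW}.
On a compact band, these assume a lower bound for the mean curvature of the boundary, which \eqref{eq:compare} does not provide for a band inside $M$.
After setting up the family index in Section~\ref{sec:index}, we remove this assumption for long bands in Section~\ref{sec:bands}.
Section~\ref{sec:existence} contains the unique continuation principle and the proof of Theorem~\ref{thm:existence}.
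Theorem~\ref{thm:obstruction} is proved in Section~\ref{sec:obstruction}.
That proof uses no index theory.
It combines a one-sided version of the duality between scalar curvature deformations and static potentials~\cite{FM,Corvino} with minimal hypersurfaces and White's theory of mean convex flows~\cite{White00}.

\section{Index-theoretic preliminaries}\label{sec:index}

In this section and the next, $N=\Sph^{m_1}_{a_1}\times\dots\times\Sph^{m_k}_{a_k}$ is a product of round spheres of dimensions $m_j\geq2$ and radii $a_j\leq1$.
We put $m=\dim N$ and $n=m+1$, and write $r$ for the second coordinate on $N\times\R$.

Let $\Cl_{p,q}$ be the complex Clifford algebra with $p$ generators of square $-1$ and $q$ generators of square $+1$.
Consider the trivial bundle over $N$ whose fiber is the graded tensor product of the algebras $\Cl_{0,m_j+1}$, and denote left multiplication by $\cb$.
If $y_j\colon N\to\R^{m_j+1}$ is the unit normal of the $j$-th factor, then $\gamma_j=\cb(e_{m_j+1})\cb(y_j)$ is a gauge transformation with Maurer--Cartan form $\omega_j=\cb(y_j)\cb(dy_j)$.
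For $s\in[0,1]^k$, we have a unitary connection and its curvature
\begin{equation}\label{eq:connection}
 \nabla^s=d+\sum_j s_j\omega_j,\qquad R^s=-\sum_j s_j(1-s_j)\,\omega_j^2,
\end{equation}
see \cite[Lemma~3.1]{LZ}.
Gluing opposite faces of the cube by the $\gamma_j$ produces a family parametrized by the torus $\Tor^k$.
The resulting bundle represents the Bott class of $\Tor^k\times N$, and this has the following consequence.

\begin{proposition}[{\cite[Lemmas~2.3 and~2.5, Section~4]{LZ}}]\label{prop:LZ}
The $\Cl_{m,0}$-linear Dirac operators of $N$ twisted by the connections $\nabla^s$ have non-zero family index in $K^k(\Tor^k)$.
\end{proposition}

We pull the family back to $N\times\R$ and add one more tensor factor $\Cl_{0,1}$, on which the generator acts by $\sigma$.
For a metric $g$, let $D_s$ be the $\Cl_{n,0}$-linear Dirac operator twisted by this bundle, and let $c$ be Clifford multiplication by tangent vectors.
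The operators $c(v)$ are skew-adjoint and anticommute with the self-adjoint operators $\cb(w)$ and $\sigma$.
Since $\sigma$ is a parallel involution, every real function $\varphi$ satisfies
\begin{equation}\label{eq:callias}
 (D_s+\varphi\sigma)^2=D_s^2+c(d\varphi)\sigma+\varphi^2.
\end{equation}

\begin{lemma}\label{lem:spinor}
Let $g$ be a metric on $N\times[-\ell,\ell]$ with $|dr|_g\leq1$.
Let $\varphi\colon(-\ell,\ell)\to\R$ be smooth, with $\varphi\to\mp\infty$ as $r\to\pm\ell$ and $|\varphi'|\leq\frac1{10}\varphi^2+C$ for some constant $C$.
Put $w=(1+\varphi^2)^{1/2}$.
Then for some $s$ there is a non-zero smooth solution of $D_s\psi+\varphi\sigma\psi=0$ on $N\times(-\ell,\ell)$ such that $w^2\psi$ and $w\nabla\psi$ are square-integrable.
\end{lemma}

\begin{proof}
Extend $g$ to $N\times\R$ so that it is the product metric outside a compact set.
For $T>0$, let $\varphi_T$ be the composition of $\varphi$ with a smooth odd function which has slope in $[0,1]$, is the identity on $[0,T]$ and is constant on $[T+1,\infty)$.
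Extend $\varphi_T$ to $\R$ by constants.

By \eqref{eq:callias}, the operators $D_s+\varphi_T\sigma$ form a Clifford-linear Fredholm family over $\Tor^k$.
Its index does not change if we deform $g$ linearly to the product metric.
For that metric the operator is the graded sum of the twisted Dirac operator of $N$ and the operator $c(\partial_r)\partial_r+\varphi_T\sigma$ on $L^2(\R;\Cl_{1,1})$.
The kernel of the latter consists of the functions $\exp(\int_0^r\varphi_T)\xi$ with $c(\partial_r)\sigma\xi=\xi$, and is an irreducible $\Cl_{1,1}$-module.
So, up to sign, the index is the one in Proposition~\ref{prop:LZ}.
It follows that for the metric $g$ some $D_{s_T}+\varphi_T\sigma$ has a non-zero $L^2$-solution $\psi_T$.

Put $w_T=(1+\varphi_T^2)^{1/2}$ and normalize $\|w_T\psi_T\|_{L^2}=1$.
We have $|dw_T|\leq|d\varphi_T|\leq\frac15w_T^2+C$.
Applying \eqref{eq:callias} to $w_T\psi_T$ gives
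\[
 \int|dw_T|^2|\psi_T|^2\geq\|D_{s_T}(w_T\psi_T)\|^2+\int\bigl(w_T^2-1-|d\varphi_T|\bigr)w_T^2|\psi_T|^2.
\]
Hence $w_T^2\psi_T$ and $D_{s_T}(w_T\psi_T)$ are bounded in $L^2$, uniformly in $T$.
By the Schr\"odinger--Lichnerowicz formula, so is $w_T\nabla\psi_T$.
The bound on $w_T^2\psi_T$ also shows that, for large $T$, half of the mass of $w_T\psi_T$ lies in a fixed compact subset of $N\times(-\ell,\ell)$.
By Rellich's lemma, a subsequence of $(s_T,\psi_T)$ converges locally on $N\times(-\ell,\ell)$ to a pair $(s,\psi)$ with $\psi\neq0$.
Elliptic regularity and lower semicontinuity of the norms give the remaining claims.
\end{proof}

\section{Rigidity of bands without boundary conditions}\label{sec:bands}

Let $g_0=dr^2+\rho(r)^2g_N$ and $\eta=\rho'/\rho$, so that
\begin{equation}\label{eq:warped}
 \scal_{g_0}=\rho^{-2}\scal_N-2m\eta'-mn\eta^2.
\end{equation}
We will modify the Schr\"odinger--Lichnerowicz formula by a divergence built from the endomorphism-valued even form
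\[
 P=P_1\wedge\dots\wedge P_k,\qquad P_j=2^{1-m_j}\sum_{q\geq0}\frac{(a_j\rho\,\omega_j)^{2q}}{(2q)!}.
\]
The coefficients of $P$ commute with $\sigma$ and with $c$.
For any metric, we let forms act on twisted spinors by Clifford multiplication, again denoted by $c$.

Choose a $g_0$-orthonormal frame $e_0=\partial_r,e_1,\dots,e_m$ adapted to the factors of $N$.
Let $I_j$ be the set of indices belonging to the $j$-th factor, and for $i\in I_j$ let $v_i=a_j\rho\,dy_j(e_i)$, a unit vector in $\R^{m_j+1}$.
For the metric $g_0$, the operators
\[
 x_0=c(e_0)\sigma,\qquad x_i=c(e_i)\cb(v_i)\quad(1\leq i\leq m)
\]
are commuting self-adjoint involutions.
Moreover, $c(e_i)$ anticommutes with $x_i$ and commutes with the others.

\begin{lemma}\label{lem:projector}
For the metric $g_0$, the operator $c(P)$ is the projection
\[
 p=\prod_{j=1}^k\Bigl(\prod_{i\in I_j}\frac{1+x_i}2+\prod_{i\in I_j}\frac{1-x_i}2\Bigr).
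\]
Let $p_i$ be obtained from this polynomial by setting $x_i=0$.
Then, for every $s$,
\begin{gather}
 c(d^{\nabla^s}P)\,\sigma=\eta\,x_0\sum_{i=1}^m(p-p_i),\label{eq:dP}\\
 \mathcal D\coloneqq\frac{\scal_N}{4\rho^2}+c(R^s)=\sum_{j}\frac1{2a_j^2\rho^2}\sum_{\substack{i,l\in I_j\\ i<l}}\bigl(1-4s_j(1-s_j)x_ix_l\bigr).\label{eq:defect}
\end{gather}
\end{lemma}

\begin{proof}
We have $a_j\rho\,\omega_j=\sum_{i\in I_j}e^i\otimes\cb(y_j)\cb(v_i)$, and therefore
\[
 \frac{(a_j\rho\,\omega_j)^{2q}}{(2q)!}=\sum_{I\subset I_j,\ |I|=2q}(-1)^q\,e^I\otimes\cb(v_I).
\]
The summand indexed by $I$ acts as $\prod_{i\in I}x_i$.
Summing over $q$ gives the formula for $c(P)$, and the case $q=1$ together with \eqref{eq:connection} gives \eqref{eq:defect}.
Since $d\omega_j=-\omega_j^2$, the forms $\omega_j^2$ are $d^{\nabla^s}$-closed for all $s$.
Thus $d^{\nabla^s}$ acts on the part of $P$ of degree $q$ as exterior multiplication by $q\eta\,dr$.
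This proves \eqref{eq:dP}, because $\sum_i(p-p_i)$ is obtained from $p$ by multiplying each monomial by its degree.
\end{proof}

\begin{theorem}\label{thm:band}
Let $\ell\geq16$, and let $\rho\colon[-\ell,\ell]\to(0,1]$ be smooth with $(\log\rho)''<0$ and $\rho'(0)=0$.
Then the metric $g_0=dr^2+\rho^2g_N$ on $N\times[-\ell,\ell]$ is length-rigid.
\end{theorem}

\begin{proof}
Let $g$ satisfy \eqref{eq:compare}.
Define
\[
 \kappa=-\tan\frac{\pi r}{2\ell},\qquad\varphi=\frac n2\eta+\kappa,\qquad\Omega=\frac m2\eta+2\kappa(1-P).
\]
Without $\kappa$, this would be the potential used in \cite{CZ}.
We have $\eta'<0$, $\kappa\eta\geq0$ and $|\kappa'|\leq\frac1{10}(1+\kappa^2)$.
In particular $|\kappa|\leq|\varphi|$, so Lemma~\ref{lem:spinor} provides $s$ and $\psi$.
We write $D=D_s$ and $d\Omega=d^{\nabla^s}\Omega$, and take real parts of all inner products.

\emph{A divergence inequality.}
In this step all operations refer to $g$.
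Let $V$ be the vector field dual to the $1$-form
\[
 v\mapsto\bigl\langle\nabla_v\psi+c(v)D\psi+c(v^\flat\wedge\Omega)\sigma\psi,\psi\bigr\rangle.
\]
Given a $g$-orthonormal frame $b_0,\dots,b_m$, let $\Omega_i$ be the Clifford action of the part of $\Omega$ which does not involve $b_i^\flat$, and put $\bar\Omega=\frac1n\sum_i\Omega_i$.
The operator $\Omega_i$ is self-adjoint and commutes with $c(b_i)$ and $\sigma$.
So $c(b_i^\flat\wedge\Omega)\sigma=c(b_i)\sigma\Omega_i$ is self-adjoint, and the Schr\"odinger--Lichnerowicz formula gives
\begin{align*}
 \dv V={}&|\nabla\psi|^2-|D\psi|^2+2\sum_i\langle\nabla_{b_i}\psi,c(b_i)\sigma\Omega_i\psi\rangle\\
 &+\bigl\langle\bigl(\tfrac14\scal_g+c(R^s)+c(d\Omega)\sigma\bigr)\psi,\psi\bigr\rangle.
\end{align*}
Since $D\psi=-\varphi\sigma\psi$, we can write $\nabla_{b_i}\psi=\xi_i+\frac\varphi nc(b_i)\sigma\psi$ with $\sum_ic(b_i)\xi_i=0$.
The first line on the right then equals
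\[
 \sum_i\Bigl(|\xi_i|^2+2\langle\xi_i,c(b_i)\sigma(\Omega_i-\bar\Omega)\psi\rangle\Bigr)-\frac mn\varphi^2|\psi|^2+2\varphi\langle\bar\Omega\psi,\psi\rangle.
\]
Completing the squares and using $\scal_g\geq\scal_{g_0}$, we obtain $\dv V\geq Q(\psi)$, where
\begin{equation}\label{eq:Q}
\begin{split}
 Q(\psi)={}&\bigl\langle\bigl(\tfrac14\scal_{g_0}+c(R^s)+c(d\Omega)\sigma-\tfrac mn\varphi^2+2\varphi\bar\Omega\bigr)\psi,\psi\bigr\rangle\\
 &-\sum_i|(\Omega_i-\bar\Omega)\psi|^2.
\end{split}
\end{equation}
This quadratic form is independent of the frame.
Indeed, $\bar\Omega$ is obtained by weighting the degree $q$ part of $\Omega$ with $1-q/n$, and the last sum is the squared norm of the tensor $v\mapsto c(v^\flat\wedge\Omega)\psi-c(v)\bar\Omega\psi$.

\emph{The form $Q$ at a point where $g=g_0$.}
Take $b_i=e_i$.
By Lemma~\ref{lem:projector},
\begin{gather*}
 \Omega_i=\tfrac m2\eta+2\kappa(1-p_i),\\
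 c(d\Omega)\sigma=x_0\Bigl(\tfrac m2\eta'+2\kappa'(1-p)-2\kappa\eta\sum_{i\geq1}(p-p_i)\Bigr).
\end{gather*}
Thus $Q$ is diagonal with respect to the joint eigenspaces of the $x_i$, and we may treat the $x_i$ as signs.
Note that $p=1$ exactly if the signs are constant on every $I_j$.
Further, $p_0=p$, and $p_i$ is the mean of the values of $p$ before and after reversing $x_i$.

Suppose that $p=1$.
Since $m_j\geq2$, we have $p_i=\frac12$ for $i\geq1$.
Hence $\bar\Omega=\frac mn\varphi$ and $\sum_i(\Omega_i-\bar\Omega)^2=\frac mn\kappa^2$.
Using \eqref{eq:warped}, we find that the eigenvalue of $Q$ is
\begin{equation}\label{eq:ground}
 \mathcal D+(1-x_0)\bigl(m\kappa\eta-\tfrac m2\eta'\bigr).
\end{equation}
This is non-negative by \eqref{eq:defect}, and positive if $x_0=-1$.

Suppose that $p=0$.
Then $p_i=\frac12$ for $q$ indices, where $q\leq2$, and $p_i=0$ for all others.
Hence $\bar\Omega=\frac m2\eta+(2-\frac qn)\kappa$ and $\sum_i(\Omega_i-\bar\Omega)^2=q(1-\frac qn)\kappa^2$.
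The eigenvalue of $Q$ is now
\[
 \mathcal D-\tfrac m2(1-x_0)\eta'+(2n-q+qx_0)\kappa\eta+2x_0\kappa'+\Bigl(3-q+\frac{(q-1)^2}n\Bigr)\kappa^2.
\]
At least one product $x_ix_l$ in \eqref{eq:defect} equals $-1$, so $\mathcal D\geq\frac12$.
The eigenvalue is therefore at least $\frac12+\kappa^2-2|\kappa'|>0$.

We conclude that $Q\geq0$, and that its null space lies in $G=\{p=1,\ x_0=1\}$.
Since $c(e_i)$ reverses exactly one sign, we also have
\begin{equation}\label{eq:orthogonal}
 c(v)G\perp G\quad\text{for every tangent vector }v.
\end{equation}

\emph{The form $Q$ at a general point.}
Let $T$ be the tangent space at the point.
For a linear map $A\colon(T,g)\to(T,g_0)$, define $Q_A$ by \eqref{eq:Q} with the forms $R^s$, $\Omega$ and $d\Omega$ replaced by their pullbacks under $A$.
Then $Q=Q_{\mathrm{id}}$.
If $A$ is an isometry, of either orientation, the previous step applies with $c(A^{-1}e_i)$ in place of $c(e_i)$.
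So $Q_A\geq0$, with null space in the corresponding subspace $G_A$.

Since $g\geq g_0$, there are a $g$-orthonormal basis $(b_i)$ and a $g_0$-orthonormal basis $(b_i')$ with $b_i=\lambda_ib_i'$ and $0<\lambda_i\leq1$.
For $t\in[-1,1]^n$, let $A_tb_i=t_ib_i'$.
The pullback of a form under $A_t$ is affine in each $t_i$, so \eqref{eq:Q} shows that $Q_{A_t}(\psi)$ is concave in each $t_i$.
Consequently,
\[
 Q\geq\sum_{t\in\{\pm1\}^n}\Bigl(\prod_i\frac{1+t_i\lambda_i}2\Bigr)Q_{A_t}\geq0.
\]
Suppose that some $\lambda_i<1$.
Then both $A=A_{(1,\dots,1)}$ and its composition $A'$ with the reflection along $b_i$ occur with positive weight.
Conjugation by $c(b_i)$ carries the involutions $x_l$ for $A$ to those for $A'$, so $G_{A'}=c(b_i)G_A$.
By \eqref{eq:orthogonal}, $G_A\cap G_{A'}=0$.
Thus $Q$ is positive definite wherever $g\neq g_0$.

\emph{Conclusion.}
We have $|V|\leq C(|\psi||\nabla\psi|+w|\psi|^2)$ and $(\ell-|r|)^{-1}\leq Cw$.
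By Lemma~\ref{lem:spinor}, the function $|V|/(\ell-|r|)$ is integrable.
Integrating $\dv V\geq Q(\psi)\geq0$ against cutoff functions of $r$ that increase to $1$, we get $Q(\psi)=0$ everywhere.
By unique continuation for Dirac-type operators, $\psi$ is non-zero on a dense set.
Hence $g=g_0$.
\end{proof}

\section{Rigid metrics on closed manifolds}\label{sec:existence}

From now on, all operations refer to $g_0$, and $\Delta=\dv\nabla$.
The linearization of the scalar curvature and its formal adjoint are given by
\[
 \Lin h=-\Delta\tr h+\dv\dv h-\langle\Ric,h\rangle,\qquad -\Lin^*u=(\Delta u)g_0-\nabla^2u+u\Ric.
\]
A function $f$ is \emph{strictly $(n-1)$-convex} at a point if $(\Delta f)g_0-\nabla^2f$ is positive definite there.
At a regular point, the level set of $f$ has unit normal $\nu=\nabla f/|\nabla f|$ and mean curvature $H_f=\dv\nu$, and
\[
 |\nabla f|H_f=\bigl((\Delta f)g_0-\nabla^2f\bigr)(\nu,\nu).
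\]
So strict $(n-1)$-convexity implies $H_f>0$.
Conversely, if $H_f>0$ at a point, then $e^{\Lambda f}$ is strictly $(n-1)$-convex there for large $\Lambda$.

The next lemma says that the set where two metrics as in \eqref{eq:compare} differ obeys the same maximum principle as a minimal hypersurface.
In the terminology of White~\cite{White16}, it is an $(n-1,0)$ subset.

\begin{lemma}\label{lem:continuation}
Let $g$ satisfy \eqref{eq:compare} and let $Z=\supp(g-g_0)$.
If $f$ is strictly $(n-1)$-convex at $z\in Z$, then $f|_Z$ does not have a local maximum at $z$.
\end{lemma}

\begin{proof}
Put $h=g-g_0\geq0$.
A smooth non-negative function $\phi$ locally satisfies Glaeser's inequality $|d\phi|^2\leq C\phi$~\cite{Glaeser}.
Applying it to $h(v,v)$ for $v=\partial_i$ and $v=\partial_i+\partial_j$ gives $|\nabla h|^2\leq C\tr h$ near $z$.
The scalar curvature is affine in the second derivatives of the metric, so
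\[
 |\scal_g-\scal_{g_0}-\Lin h|\leq C\bigl(|h|^2+|\nabla h|^2+|h||\nabla^2h|\bigr).
\]
Hence $\Lin h\geq-C\tr h$ on a small closed ball $B$ around $z$, with $C$ depending on $g$.

Suppose that $f|_Z$ has a local maximum at $z$.
After subtracting $f(z)+\operatorname{dist}(z,\cdot)^4$ and shrinking $B$, we may assume that $f$ is strictly $(n-1)$-convex on $B$, that $f(z)=0$, and that $f<0$ on $Z\cap B\setminus\{z\}$.
For small $\delta>0$, let $t=\max(f+\delta,0)$.
Then $Z\cap\supp t$ avoids $\partial B$, and $t\leq\delta$ on $Z\cap B$.
On $Z\cap B$ we have
\[
 -\Lin^*(t^3)=6t\bigl(|df|^2g_0-df\otimes df\bigr)+3t^2\bigl((\Delta f)g_0-\nabla^2f\bigr)+t^3\Ric\geq c_0t^2g_0,
\]
where $c_0>0$ is independent of $\delta$.
Integration by parts yields
\[
 c_0\int_Bt^2\tr h\leq-\int_Bt^3\Lin h\leq C\delta\int_Bt^2\tr h.
\]
For small $\delta$ this forces $h=0$ near $z$, contradicting $z\in Z$.
\end{proof}

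\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Scale $N$ so that all radii are at most $1$, and let $\ell=16$ and $\rho=e^{-r^2}$.
Insert the band $N/\Gamma\times[-\ell,\ell]$ between $W_-$ and $W_+$.
Using collars, extend the coordinate $r$ to $|r|\leq\ell+1$.
By hypothesis, there is a Morse function $f$ on $W_-\sqcup W_+$ with indices $\leq n-2$ which equals $\ell-|r|$ on the collars and is less than $-1$ elsewhere.
The same formula extends $f$ slightly into the band.

Near each critical point, choose coordinates $(x,y)$ in which $f=\mathrm{const}-\frac1n|x|^2+|y|^2$.
As there are at least two $y$-coordinates, $f$ is strictly $(n-1)$-convex for the Euclidean metric of this chart.
Let $g_1$ be a metric on $M$ which is Euclidean in these charts and equals $dr^2+\rho^2g_N$ for $|r|\leq\ell+1$.
For this metric, $H_f>0$ on the collars and at all regular points near the critical set.

Let $\beta$ be a smooth non-decreasing function on $(-\infty,0]$ with $\beta=0$ near $0$ and $\beta'=1$ on $(-\infty,-1]$.
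Define $g_0=e^{2\Lambda\beta(f)}g_1$ on $W_\pm$, and $g_0=g_1$ on the band.
Up to a positive factor, the conformal change adds $(n-1)\Lambda\beta'(f)|df|_{g_1}$ to $H_f$.
It preserves strict $(n-1)$-convexity at the critical points.
So for large $\Lambda$ we have $H_f>0$ at all regular points of $W_\pm$.
(Mean convex Morse functions of this kind are studied in \cite{GromovPS}.)

Let $g$ satisfy \eqref{eq:compare}.
Theorem~\ref{thm:band}, applied on the cover $N\times[-\ell,\ell]$, shows that $Z=\supp(g-g_0)$ lies in $W_-\sqcup W_+$.
If $Z$ were non-empty, $f|_Z$ would attain a maximum.
At that point either $f$ or an exponential of $f$ is strictly $(n-1)$-convex, contradicting Lemma~\ref{lem:continuation}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simply-connected}]
Let $W_-\subset X$ be a disk and $W_+$ the closure of its complement.
View $W_+$ as a bordism starting at $\partial W_+$.
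Both are simply connected and $\dim X\geq5$, so there is a Morse function without critical points of index $0$ or $1$~\cite[Theorem~8.1]{Milnor}.
Its negative gives a handle decomposition of $W_+$ with indices $\leq\dim X-2$.
Now apply Theorem~\ref{thm:existence} to $W_\pm$, or to $W_\pm\times N/\Gamma$.
\end{proof}

\section{Manifolds without extremal metrics}\label{sec:obstruction}

Let $(M,g_0)$ be closed and connected of dimension $n\geq3$.
We begin with two formulas for $\Lin$.
Let $r$ be a function without critical points on an open set.
Its level sets $\Sigma_r$ have unit normal $\nu$, mean curvature $H$, second fundamental form $A$ and lapse $v=|dr|^{-1}$.
For a symmetric $2$-tensor $h$ and a function $\alpha$,
\begin{align}
 \Lin(\chi(r)h)&=\chi\Lin h-\chi''v^{-2}\tr_{\Sigma_r}h+\chi'\gamma_h,\label{eq:cutoff}\\
 \Lin(\alpha\,\nu^\flat\otimes\nu^\flat)&=-v^{-2}\dv_{\Sigma_r}(v^2\nabla^{\Sigma_r}\alpha)+H\nu(\alpha)+\alpha\bigl(2\nu(H)+H^2+|A|^2\bigr),\label{eq:lapse}
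\end{align}
where $\gamma_h$ is a smooth function independent of $\chi$.
The first formula is the Leibniz rule.
The second follows by varying the lapse, as in Bartnik~\cite{Bartnik}, in the identity
\[
 \scal=\scal_{\Sigma_r}-2v^{-1}\Delta_{\Sigma_r}v-2\nu(H)-H^2-|A|^2.
\]
In particular, if $H=H(r)>0$ is constant on each leaf and $b(r)\geq0$, then
\begin{equation}\label{eq:cmc}
 \Lin\bigl(bH^{-2}\,\nu^\flat\otimes\nu^\flat\bigr)\geq\frac{b'}{vH}.
\end{equation}

Let $\Sigma$ be a closed connected two-sided stable minimal hypersurface, with Jacobi operator $J=\Delta_\Sigma+|A|^2+\Ric(\nu,\nu)$.
Then $\Sigma=\Sigma_0$ is a leaf of a smooth local foliation $(\Sigma_r)$ by graphs of constant mean curvature $H(r)$, compare \cite{BBN}.
To see this, apply the inverse function theorem to $(\phi,a)\mapsto(H(\operatorname{graph}\phi)-a,\int_\Sigma\phi)$, where $a\in\R$.
The initial velocity of the leaves is positive: it is a first eigenfunction if $J$ has a kernel, and a multiple of $(-J)^{-1}1$ otherwise.

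\begin{definition}
A \emph{substatic weight} on an open subset of $M$ is a non-negative Radon measure $u$ such that $\int\Lin h\,du\leq0$ for all smooth compactly supported $h\geq0$.
\end{definition}

For a smooth density, this is the substatic inequality $\Lin^*u\leq0$, see \cite{LiXia}.
Parts (2) and (3) of the next lemma are modeled on results for static potentials~\cite{HMM}.

\begin{lemma}\label{lem:weights}
Let $u$ be a substatic weight on $M$, and let $\Sigma$ be a closed connected two-sided stable minimal hypersurface.
\begin{enumerate}
\item The measure $u$ has a bounded density of class $H^1$. The density can be chosen to agree everywhere with its trace on each hypersurface on which that trace is continuous.
\item Either $u=0$ everywhere on $\Sigma$, or $u>0$ everywhere on $\Sigma$.
\item If $u>0$ on $\Sigma$ and $\Sigma$ minimizes area in its homology class, then so do the leaves $\Sigma_r$ for small $|r|$.
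\end{enumerate}
\end{lemma}

\begin{proof}
(1) Testing with $h=\phi g_0$ gives $(n-1)\Delta u+\scal_{g_0}u\geq0$.
Thus $(1-\Delta)u\leq Cu$, and so $u\leq C^j(1-\Delta)^{-j}u$ for all $j$.
Hence $u$ is bounded and $\Delta u\geq-C$.
The Caccioppoli inequality gives $u\in H^1$ and $\int_{B_t(z)}|\nabla u|^2\leq Ct^{n-2}$.
Define $u(z)$ as the limit of the essential suprema over $B_t(z)$ as $t\to0$.
By the weak Harnack inequality, the rescalings $u(z+t\,\cdot)$ in a chart converge in $L^1$ to the constant $u(z)$.
They are bounded in $H^1$, so their traces on a hyperplane converge weakly to $u(z)$ as well.
This proves (1).
We note that the traces of an $H^1$-function on the leaves of a foliation depend continuously on the leaf in $L^2$.

(2) Let $r$ be the signed distance to $\Sigma$.
In \eqref{eq:lapse}, take $\alpha=\phi\,\varepsilon^{-1}a(r/\varepsilon)$, where $\phi\geq0$ is a function on $\Sigma$ and $a\geq0$ is a bump function of integral one.
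On $\Sigma$ we have $H=0$ and $\nu(H)=-|A|^2-\Ric(\nu,\nu)$.
As $\varepsilon\to0$, the term $H\nu(\alpha)$ contributes $-\nu(H)\phi$, and we obtain
\[
 \int_\Sigma u\,\bigl(\Delta_\Sigma\phi+\Ric(\nu,\nu)\phi\bigr)\geq0.
\]
So the distribution $\Delta_\Sigma u+\Ric(\nu,\nu)u$ is non-negative.
By stability, its pairing with a positive first eigenfunction of $J$ is non-positive.
It therefore vanishes, and the trace of $u$ is smooth.
The claim follows from (1) and the strong maximum principle.

(3) The function $U(r)=\int_{\Sigma_r}u$ is continuous and positive for small $|r|$.
Suppose that $H(r_2)>0$ for some small $r_2>0$.
Choose $r_1\in[0,r_2)$ with $H(r_1)=0$ and $H>0$ on $(r_1,r_2]$.
By \eqref{eq:cmc}, we have $\int b'U/H\,dr\leq0$ for all $b\geq0$ compactly supported in $(r_1,r_2)$.
So $U/H$ is non-decreasing, which is impossible because it tends to $+\infty$ at $r_1$.
Thus the area of $\Sigma_r$ is non-increasing for small $r>0$, and hence constant.
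The same argument applies on the other side.
\end{proof}

We say that a closed set $Z$ has the \emph{barrier property} if $H_f(z)\leq0$ whenever $f|_Z$ has a local maximum at a regular point $z$ of $f$.
The first part of the next lemma is dual to Lemma~\ref{lem:continuation}.

\begin{lemma}\label{lem:support}
Let $u$ be a bounded substatic weight of class $H^1$ on an open set.
\begin{enumerate}
\item The support of $u$ has the barrier property.
\item If $u$ has zero trace on a regular level set $\Sigma=\{r=0\}$, then $u\,1_{\{r>0\}}$ is again a substatic weight of class $H^1$.
\item If in addition $\Sigma$ is connected and minimal, then the support of $u\,1_{\{r>0\}}$ either contains $\Sigma$ or is disjoint from it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $f|_{\supp u}$ has a local maximum at $z$ with $H_f(z)>0$.
Modify $f$ and define $B$ and $t=\max(f+\delta,0)$ as in the proof of Lemma~\ref{lem:continuation}.
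After cutting off away from $\supp u$, we may use $h=t^3\nu^\flat\otimes\nu^\flat$ as a test tensor.
By \eqref{eq:lapse}, we have $\Lin h\geq t^2(c_0-C\delta)$ on $\supp u$, where $c_0>0$.
For small $\delta$ this gives $\int u\,\Lin h>0$, a contradiction.

(2) Given $h\geq0$, apply \eqref{eq:cutoff} with $\chi=\min(\max(r/\varepsilon,0),1)$.
This is permitted by smoothing, since the traces of $u$ depend continuously on $r$.
The term with $\chi''$ contributes zero at $r=0$ and a non-negative amount at $r=\varepsilon$.
The term with $\chi'$ tends to zero as $\varepsilon\to0$.
Hence $\int_{\{r>0\}}u\,\Lin h\leq0$.

(3) We follow the argument of Solomon--White~\cite{SW}.
Let $Z^+$ be the support in question, and take $r$ to be the signed distance.
If the claim fails, there is a small ball $B\subset\Sigma$ with center $z\in Z^+$ and $\partial B\not\subset Z^+$.
On $B$, the implicit function theorem provides graphs with small prescribed constant mean curvature and small prescribed boundary values.
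Fix a small $\tau_0>0$, and then a much smaller non-zero function $\beta\geq0$ supported in $\partial B\setminus Z^+$.
Let $\phi_\tau$ have boundary values $\beta-\tau$ and mean curvature $-\varepsilon$ with respect to the upward normal.
For $\varepsilon=0$, the maximum principle gives $\phi_{\tau_0}<0$ and $\phi_0(z)>0$.
So for small $\varepsilon,\tau_1>0$ we still have $\phi_{\tau_0}<0$ and $\phi_{\tau_1}(z)>0$.
For some $\tau\in(\tau_1,\tau_0)$, the function $f=\phi_\tau-r$ therefore has maximum zero on the part of $Z^+$ lying over $\bar B$.
The maximum is attained over the interior of $B$, and there $H_f=\varepsilon$.
This contradicts (1) and (2).
\end{proof}

We now show how to deform the metric in a region that carries no weight.

\begin{lemma}\label{lem:deformation}
Let $O\subset M$ be a non-empty open set on which every substatic weight on $M$ vanishes.
Suppose that $O$ is the union of a compact domain and finitely many disjoint collars $\Sigma\times(0,r_0]$ attached to its boundary, which extend to immersions of $\Sigma\times[0,r_0]$.
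Suppose that their leaves have constant mean curvature $H(r)$, with $H(0)=0$ and $H(r)>0$ for $r>0$.
Then $g_0$ is not length-extremal.
\end{lemma}

\begin{proof}
There is a smooth tensor $h_0\geq0$ on $M$ with $\Lin h_0>0$ on $\bar O$.
Otherwise, the Hahn--Banach theorem in $C(\bar O)$ would separate the cone $\{\Lin h:h\geq0\}$ from the open cone of positive functions.
This would give a non-zero substatic weight on $M$ supported in $\bar O$, hence in the null set $\partial O$, contrary to Lemma~\ref{lem:weights}(1).
Adding a small multiple of $g_0$, we may assume that $h_0$ is positive definite.

We modify $h_0$ on each collar.
Choose $\chi$ with $\chi(0)=0$, $\chi'(0)>0$, $\chi=1$ near $r_0$, and $\chi''\leq-\Lambda\chi'\leq0$.
For example, let $\chi'$ be a multiple of $e^{-\Lambda r}$ times a non-increasing cutoff function.
For large $\Lambda$, formula \eqref{eq:cutoff} shows that $h_1=\chi h_0$ still satisfies $\Lin h_1>0$ on $O$.
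Moreover, $|h_1|\leq Cr$.

Let $\zeta\geq0$ be a smooth function which is $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$.
For small $\delta>0$, another application of \eqref{eq:cutoff} gives
\[
 \Lin\bigl(\zeta(r/\delta)h_1\bigr)\geq-C/\delta\quad\text{for }2\delta\leq r\leq3\delta.
\]
To compensate for this, choose a smooth bounded non-decreasing function $\beta$ which vanishes on $(-\infty,1]$, equals $e^{-1/(t-1)}$ for $t$ slightly greater than $1$, and has $\beta'>0$ on $(1,3]$.
Let $\chi_1\geq0$ be a cutoff function which is $1$ on $[0,r_0/2]$ and $0$ near $r_0$.
Put
\[
 h_2=\chi_1\,bH^{-2}\,\nu^\flat\otimes\nu^\flat,\qquad b(r)=C_1\delta\,\beta(r/\delta).
\]
By \eqref{eq:cmc}, $\Lin h_2$ is non-negative for $r\leq r_0/2$ and positive for $\delta<r\leq3\delta$.
Since $H(r)\leq Cr$, it exceeds $C/\delta$ on $[2\delta,3\delta]$ if $C_1$ is a large constant independent of $\delta$.
On $[r_0/2,r_0]$ it tends to zero uniformly as $\delta\to0$.

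So for small $\delta$, the tensor $h=\zeta(r/\delta)h_1+h_2\geq0$ satisfies $\Lin h>0$ on $O\setminus\{r\leq\delta\}$ and extends smoothly by zero to $M$.
The choice of $\beta$ near $1$ and \eqref{eq:cmc} ensure that $|h|^2+|\nabla h|^2+|\nabla^2h|^2\leq C\Lin h$ near $r=\delta$, and hence everywhere.
By Taylor's theorem, $\scal_{g_0+th}\geq\scal_{g_0}+\frac t2\Lin h$ for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Let $g_0$ be any metric on $M$.
Since $n\leq7$, every class in $H_{n-1}(M;\Z)$ has an area-minimizing representative, and each such representative is a sum of disjoint smooth closed oriented hypersurfaces with multiplicities~\cite{Simon}.
Each component minimizes area in its own class.
By the hypothesis on the cup product, we thus find connected minimizers $\Sigma^1$ and $\Sigma^2$ whose Poincar\'e duals have non-zero product.
They are distinct, and every hypersurface homologous to $\Sigma^1$ meets $\Sigma^2$.
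Put $X=\Sigma^1\cup\Sigma^2$.
By Lemma~\ref{lem:weights}(2), each substatic weight on $M$ is either positive on $X$ or zero on $X$.

\begin{proposition}\label{prop:fibration}
If some substatic weight $u$ on $M$ is positive on $X$, then $M$ fibers over the circle.
\end{proposition}

\begin{proof}
Let $\mathcal M$ be the set of connected area-minimizing hypersurfaces of multiplicity one in the class of $\Sigma^1$.
Each member meets $\Sigma^2$, so $u$ is positive on it.
By Lemma~\ref{lem:weights}(3), it has a product neighborhood foliated by members of $\mathcal M$.

Any sequence in $\mathcal M$ subconverges smoothly, possibly with multiplicity, to an oriented minimizer~\cite{Simon}.
The limit is two-sided, so connectedness forces it to lie in $\mathcal M$.
Hence the union of the members of $\mathcal M$ is open and closed, and equals $M$.

In codimension one, the least area in the class $2[\Sigma^1]$ is twice that in $[\Sigma^1]$~\cite[5.10]{Federer}.
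The sum of two members of $\mathcal M$ is therefore minimizing and has smooth support, so the two are equal or disjoint.
Thus $\mathcal M$ is a foliation by compact leaves with product neighborhoods, and its leaf space is a circle.
\end{proof}

Suppose now that $M$ does not fiber over the circle, so that all substatic weights vanish on $X$.
Let $Z$ be the closure of the union of their supports.
It is the support of a single weight $u$, namely of a suitable countable sum.
In particular, $Z$ has the barrier property.

\begin{proposition}\label{prop:domain}
The set $Z$ is contained in a compact domain $K\neq M$, possibly empty, with smooth strictly mean convex boundary.
\end{proposition}

\begin{proof}
Take a small ball in $\Sigma^1\setminus\Sigma^2$ whose boundary contains a point $z\in\Sigma^2$.
By Hopf's boundary point lemma, the two hypersurfaces are transverse at $z$.
Choose coordinates $(y_1,y_2,y')$ centered at $z$ with $\Sigma^i=\{y_i=0\}$, and put
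\[
 f=-|y_1|-|y_2|+\Lambda(|y_1|-|y_2|)^2-|y'|^2.
\]
On each of the four closed quadrants, $f$ is the restriction of a smooth function which is regular at $z$ and has $H_f(z)>0$ if $\Lambda$ is large.
Fix such a $\Lambda$ and a closed ball $B$ around $z$ on which these properties persist and $f<0$ away from $z$.
By two applications of Lemma~\ref{lem:support}(2), the restriction of $u$ to a quadrant is a substatic weight near $z$.
By Lemma~\ref{lem:support}(1), its support does not contain $z$.
Thus $z\notin Z$.
Lemma~\ref{lem:support}(3), applied to both sides of $\Sigma^1$ and $\Sigma^2$, now gives $Z\cap X=\emptyset$.

Choose $\varepsilon>0$ so that the closure of $G_0=B\cap\{f>-\varepsilon\}$ avoids $Z$ and $\partial B$.
Since $\Sigma^i$ is connected, it carries a function $\theta_i$ whose critical points all lie in an open disk $B_i$ with closure in $G_0$.
For large $\Lambda'$, the function $\phi_i=e^{\Lambda'\theta_i}$ satisfies $J\phi_i>0$ outside $B_i$.
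Let $G_i$ be the open region between the normal graphs of $\pm t\phi_i$.
With respect to the normal pointing into $G_i$, these graphs have mean curvature $tJ\phi_i+O(t^2)$.
For small $t>0$, this is positive outside $G_0$, and $\bar G_i$ avoids $Z$.

Therefore $M\setminus(G_0\cup G_1\cup G_2)$ contains $Z$ in its interior and is locally an intersection of smooth strictly mean convex domains.
We obtain $K$ by rounding its corners, that is, as a regular sublevel set of a regularized maximum of strictly $(n-1)$-convex defining functions.
\end{proof}

Let $K_t$ be the level set flow of $K$, which is the largest weak set flow starting in $K$~\cite{HW}.
The constant family $Z$ is a weak set flow.
Indeed, when a smoothly moving compact domain first reaches $Z$, its outward velocity at the point of contact is non-negative.
By the barrier property, the outward component of its mean curvature vector is non-positive there.
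So the velocity is at least this component, which is the defining condition in \cite{HW}.
Hence $Z\subset K_\infty=\bigcap_tK_t$, and all substatic weights vanish on the non-empty open set $O=M\setminus K_\infty$.

We use the following theorem of White~\cite[Section~3 and Theorem~11.1]{White00}, valid for $n\leq7$.
The sets $K_t$ are strictly decreasing as long as they are non-empty.
The set $K_\infty$ has finitely many components, each of which is a smooth closed minimal hypersurface or a compact domain with smooth minimal boundary.
As $t\to\infty$, the boundaries $\partial K_t$ converge smoothly to $\partial K_\infty$, with two sheets along components of the first kind and with one sheet otherwise.

Thus the completion of $O$ in its path metric is a compact manifold with minimal, possibly empty, boundary.
Let $\Sigma$ be a boundary component, with normal pointing into $O$.
For large $t$, the part of $\partial K_t$ near $\Sigma$ is the graph of a positive function which decreases to zero.
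Its mean curvature is positive by the parabolic strong maximum principle.
The graph of any small positive function over $\Sigma$ is touched from above by one of these graphs, and so has positive mean curvature at some point.
Applied to small multiples of a first eigenfunction of $J$, this shows that $\Sigma$ is stable.
Applied to the constant mean curvature leaves $\Sigma_r$, it shows that $H(r)>0$ for small $r>0$.
By Lemma~\ref{lem:deformation}, the metric $g_0$ is not length-extremal.
\end{proof}

\begin{remark}
We record what the arguments leave open.
Theorem~\ref{thm:existence} gives no control on the sign of the scalar curvature, and we do not know whether a simply connected manifold of positive scalar curvature always has a length-rigid metric of positive scalar curvature.
The construction does not address area-extremality either, since the potential in Lemma~\ref{lem:spinor} requires a bound on $|dr|_g$.
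The restriction $n\leq7$ in Theorem~\ref{thm:obstruction} enters only through the regularity of minimal hypersurfaces.
Finally, closed oriented three-manifolds of positive scalar curvature have trivial cup product on $H^1$, so Theorem~\ref{thm:obstruction} does not decide Gromov's question in dimension three.
\end{remark}

\end{document}
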